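\documentclass[12pt]{article}

\usepackage[all]{xy}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Eoo}{E_\infty}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mfin}{\mathcal{M}^{\mathrm{fin}}}
\newcommand{\Brhat}{\widehat{\mathrm{Br}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\uG}{\underline{\Gamma}}
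\newcommand{\syn}{\mathrm{syn}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\colim}{\operatorname*{colim}}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{Brave new global moduli\\ for K3 surfaces of finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every odd prime $p$ and every degree, the structure sheaf of the
moduli stack of polarized K3 surfaces of finite height over
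$\ZZ_{(p)}$ is refined to a sheaf of even periodic $\Eoo$ ring spectra
whose formal group is the formal Brauer group. This is the largest open
substack on which that formal group is Landweber exact. The proof uses
F-gauges to describe the neighborhood of each height stratum, tempered
cohomology to lift this description, and a form of T-duality to glue the
heights. The formal deformation spaces also carry $\Eoo$ K3 spectra at
all finite heights, and the automorphism groups act on them, whether
they are tame or not.
\end{abstract}

\section*{Introduction}

The moduli stack of elliptic curves carries a sheaf of $\Eoo$ ring
spectra by the theorem of Goerss, Hopkins and Miller. A theorem of Lurie
extends this to stacks whose deformation theory is that of a
one-dimensional $p$-divisible group, see \cite{Lur18}, \cite{BL10} and
\cite{Dav20}. K3 surfaces also have one-dimensional formal groups, the
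formal Brauer groups of \cite{AM77}, and their finite heights go up to
ten. The idea of building cohomology theories from them goes back to
Hopkins and Morava, see the account in \cite{Szy10}.

Szymik showed in \cite{Szy10} that the local rings of the moduli stack at
surfaces of finite height are realized by ring spectra up to homotopy. In
\cite{Szy09} he treated the formal deformation space of an
\emph{ordinary} polarized K3 surface in odd characteristic. Its spectrum
has an $\Eoo$ structure, determined up to equivalence by a
$\theta$-algebra, and the automorphism group acts on it if that group is
tame. The construction of a sheaf, on the ordinary locus and beyond, was
left open there, and the problem is posed again in \cite{Pro18}. Morava
\cite{Mor07} mentions unpublished work of Hopkins, which I have not seen.
I know of no earlier construction of $\Eoo$ structures on these
deformation spaces at any height $h\geqslant2$.

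This paper constructs the sheaf. Theorem~\ref{thm:main} says that,
\emph{for every odd prime $p$ and every degree, the whole finite height
locus of the moduli stack over $\ZZ_{(p)}$ carries a sheaf of even
periodic $\Eoo$ ring spectra which realizes the formal Brauer group.}
Theorem~\ref{thm:local} extends the local results of \cite{Szy09} from
height one to all finite heights and removes the tameness hypothesis.
Landweber exactness fails at every supersingular point, so the range is
optimal for Landweber exact theories. I do not decide whether there are
$\Eoo$ K3 spectra of another kind at supersingular points, and the
prime~$2$ is not treated.

The difficulty is the lack of a Serre-Tate theorem. For ordinary surfaces
the enlarged formal Brauer group controls the deformations \cite{Nyg83},
but at height $h$ it misses $h-1$ parameters, see \cite{NO85} and
\cite{Yu07}. Near such a surface, the second cohomology is built from the
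formal Brauer group $G$, an \'etale quadratic lattice $N$, and the dual
of $G$. It is determined by an extension class $e$ of $N$ by $G$ and a
trivialization of the square of $e$. That square has coefficients in
$\wedge^2G$, which accounts for the missing parameters. Topology supplies
$\wedge^2G$ through the cohomology of Eilenberg-Mac\,Lane spaces, by
\cite{RW80}, \cite{HL13} and \cite{Lur19}.

Informally, the spectrum at height $h$ is the ring of Lubin-Tate cochains
on the fiber of the map $K(N^\vee,2)\to K(\ZZ_p,4)$ given by the quadratic
form. Lowering the height by one adds a hyperbolic plane to $N$. The
comparison of the two descriptions is an algebraic surgery in the sense
of \cite{Ran80}, modeled on topological T-duality \cite{BS05} and on the
twisted characters of \cite{Sta15}. These pictures serve only as a guide
and are not used in the proofs. The heights are finally assembled by
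chromatic fracture, as in \cite{Beh14}.

The text is organized as follows. Section~\ref{sec:K3} constructs the
slope filtration along the height strata, and Section~\ref{sec:data}
extracts the extension data from it. Section~\ref{sec:lifts} lifts these
data to $\Eoo$ rings and compares different heights.
Section~\ref{sec:sheaf} applies this to construct the sheaf, and
Section~\ref{sec:symmetries} deals with automorphisms.

\section{K3 surfaces of finite height}\label{sec:K3}

In this section we fix notation for the height strata and describe the
cohomology of the universal K3 surface along them. The prime $p$ is odd
throughout.

\subsection{The moduli stack and its strata}

Let $\M$ be the Deligne-Mumford stack over $\ZZ_{(p)}$ of K3 surfaces with
a primitive polarization $L$ of degree $2d$, see \cite{Riz06}. We allow
$p$ to divide $d$. A $p$-primitive polarization as in \cite{Szy09} is a
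prime-to-$p$ multiple of a primitive one, with the same deformations and
automorphisms.

Let $\Mfin$ be the complement of the supersingular locus of the special
fiber. It is smooth of relative dimension $19$, by \cite[1.6]{Del81} and
\cite[2.2]{Ogu79}. The Hodge bundle $\omega$ is the cotangent space of
the formal Brauer group $\Brhat$. A \emph{chart} is an affine scheme
$U=\Spec R$, \'etale over $\Mfin$, on which $\omega$ is trivial. A sheaf
on the charts is the same as a sheaf on the \'etale site.

On a chart we have the Landweber ideals $\fa_h=(p,v_1,\dots,v_{h-1})$ of
$\Brhat$. Finite heights are at most $10$, so $\fa_{11}=R$. For a
noetherian $R$-algebra $S$, let $\LL_hS$ be the $\fa_h$-adic completion
of $S[v_h^{-1}]$. For a non-empty set
$I=\{h_1<\dots<h_r\}\subset\{1,\dots,10\}$ put
\[
  R_I=\LL_{h_1}\cdots\LL_{h_r}R,
\]
and write $R_h$ for $R_{\{h\}}$. There are natural maps $R_J\to R_I$ for
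$J\subset I$. A map of $\FF_p$-algebras is \emph{relatively perfect} if
its relative Frobenius is an isomorphism.

\begin{lemma}\label{lem:fracture}
The rings $R_I$ are regular and flat over $R$, and $R/p\to R_I/p$ is
relatively perfect. The derived limit of the $R_I$ is the $p$-adic
completion $\hat R$.
\end{lemma}

\begin{proof}
Localizations and completions of noetherian rings are flat and preserve
regularity. If Frobenius is finite, they commute with Frobenius
pushforward, and so they are relatively perfect.

On noetherian rings, $\LL_h$ agrees with its derived version, which
preserves finite limits. The ring $R^\wedge_{\fa_h}$ is the derived
pullback of
\[
  \LL_hR\longrightarrow\LL_h(R^\wedge_{\fa_{h+1}})
  \longleftarrow R^\wedge_{\fa_{h+1}},
\]
because modulo $\fa_h$, in the Koszul sense, this is the arithmetic
square for $v_h$. By descending induction, $R^\wedge_{\fa_h}$ is the
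derived limit over the non-empty $I\subset\{h,\dots,10\}$.
\end{proof}

\subsection{F-gauges associated with K3 surfaces}

An \emph{F-gauge} over a $p$-complete ring $S$ is a perfect complex on the
syntomification $S^\syn$ of Drinfeld and Bhatt-Lurie, see \cite{Bha22}.
Weights are Hodge-Tate weights, normalized so that $\OO\{1\}$ has
weight~$1$.

\begin{theorem}\label{thm:dieudonne}
{\upshape(\cite[Theorem A]{GM24}, \cite[Theorems A and B]{MM25})}
There is an exact equivalence, compatible with base change, between
vector bundles $\cV$ on $S^\syn$ with weights in $\{0,1\}$ and
$p$-divisible groups $G$ over $S$. The height of $G$ is the rank of $\cV$,
its dimension is the multiplicity of the weight $1$, and naturally
\[
  \RG(S^\syn,\cV/p^n)\simeq\RG_{\mathrm{fppf}}(\Spf S,G[p^n]).
\]
\end{theorem}

We use this to identify bundles of weight $0$ with lisse
$\ZZ_p$-sheaves.

Let $f\colon X\to\Spf\hat R$ be the universal surface. The complex
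$\mathrm{R}f^\syn_*\OO\{1\}$ is perfect and commutes with base change.
Its crystalline and filtered de Rham realizations are the usual ones, up
to the twist. See \cite{Bha22}, \cite{GL23} and
\cite[Section 2.5]{MY26}. For an $R$-algebra $A$ in which $p$ is
nilpotent, its cohomology over $A^\syn$ is
\begin{equation}\label{eq:Gm}
  \RG_{\mathrm{et}}(X_A,\mathbb{G}_m)^\wedge_p[-1]
\end{equation}
by \cite[7.5.6]{BhL22}.

The Hodge cohomology of a K3 surface lies in even total degrees. Hence
the cohomology sheaves of this complex are vector bundles. They are
$\OO\{1\}$, a bundle $\cH$ of rank $22$, and $\OO\{-1\}$, in degrees $0$,
$2$ and $4$. For the last one, note that its twist by $\{1\}$ is lisse of
rank one and is trivialized by $c_1(L)^2/2d$. The bundle $\cH$ has
weights $(1,0^{20},-1)$. It carries the perfect symmetric cup pairing and
the section $\ell=c_1(L)$.

\subsection{The slope filtration}

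For a $p$-divisible group $G$, let $G^\circ$ be its formal completion
along the zero section, taken over rings in which $p$ is nilpotent.

\begin{proposition}\label{prop:slope}
Over $R_h$ there is an isotropic subbundle $\cT_h\subset\cH$ with weights
$(1,0^{h-1})$ which, at the geometric points of $\Spec(R_h/\fa_h)$, is the
part of crystalline cohomology of slope less than $1$. It is unique, also
after base change to any noetherian $\fa_h$-complete $R_h$-algebra. Let
$G_h$ be its $p$-divisible group.
\begin{itemize}
\item[(a)] The section $\ell$ lies in $\cT_h^\perp$ and spans a subbundle
of the lisse sheaf $\cT_h^\perp/\cT_h$.
\item[(b)] The inclusion $\cT_h\subset\cH$ induces an isomorphism
$G_h^\circ\cong\Brhat$.
\item[(c)] For $a<b$ we have $\cT_a\subset\cT_b$ over $R_{\{a,b\}}$,
compatibly with {\upshape(b)}.
\end{itemize}
\end{proposition}

\begin{proof}
Let $O$ be the split orthogonal group of rank $22$ over $\ZZ_p$, and $P$
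the stabilizer of an isotropic summand of rank $h$. Let $\mu$ be a
cocharacter of $P$ with weights $(1,0^{20},-1)$ whose line of weight $1$
lies in that summand. Then $\cH/p^n$ is a point of the stack
$\mathrm{BT}^{O,\mu}_n$ of \cite{GM24}. Its isotropic subbundles with the
stated weights are the lifts to $\mathrm{BT}^{P,\mu}_n$.

By \cite[Theorems D and G]{GM24}, both are smooth $p$-adic formal
algebraic stacks, and deformations along a square-zero extension are the
deformations of the Hodge filtration. These are governed by the weight
$1$ part of the Lie algebra, which is the same for $P$ and $O$. So the
lifts form an \'etale stack over $\Spf\hat R$. It is an algebraic space,
since its geometric points have no automorphisms. For a noetherian
$\fa_h$-complete ring $S$, its sections over $S$, over $S/\fa_h$ and over
the perfection of $S/\fa_h$ therefore agree. They are determined by their
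values at geometric points, which proves uniqueness.

For existence we may now work over the perfection of $R_h/\fa_h$. There,
vector bundle F-gauges embed fully faithfully into F-crystals. The Newton
slopes are $1-1/h$, $1$ and $1+1/h$, with multiplicities $h$, $22-2h$ and
$h$, see \cite[II.7.2]{Ill79}. The break point $(h,h-1)$ lies on the Hodge
polygon, so the first slope splits off by \cite[2.4.2]{Kat79}. This
summand is isotropic for reasons of slope.

(a) The group $G_h$ is connected at the closed points, so
$\Hom(\cT_h,\OO)=0$. Hence $\ell\in\cT_h^\perp$. At a closed point,
$\ell$ lies in the summand of slope $1$ and is not divisible by $p$, see
\cite[1.4]{Ogu79}.

(b) Let $A$ be an $R_h$-algebra in which $p$ is nilpotent, and
$\mathfrak{n}$ a nilpotent ideal. Write $\HH^*(\mathfrak{n};-)$ for the
cohomology of $A^\syn$ relative to $(A/\mathfrak{n})^\syn$. Let $K$ be the
cofiber of $\OO\{1\}\to\mathrm{R}f^\syn_*\OO\{1\}$. By \eqref{eq:Gm} and
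the definition of the formal Brauer group,
$\HH^3(\mathfrak{n};K)=\Brhat(\mathfrak{n})$. Using
Theorem~\ref{thm:dieudonne} and $\cH[-2]\to K$, we get natural
homomorphisms
\[
  G_h^\circ(\mathfrak{n})\longrightarrow\HH^1(\mathfrak{n};\cT_h)
  \longrightarrow\HH^1(\mathfrak{n};\cH)
  \longrightarrow\Brhat(\mathfrak{n}).
\]
Both formal groups have dimension one. So it suffices to prove
injectivity for $\mathfrak{n}=(\epsilon)\subset k[\epsilon]$ at each
geometric closed point.

The first map is injective because its source is killed by $p$. The third
is injective because the cofiber of $\cH[-2]\to K$ lies in degree $4$. For
the second we need $\HH^0(\mathfrak{n};\cH/\cT_h)=0$. Here relative
cohomology is a summand of absolute cohomology, and $\cH/\cT_h$ is an
extension of $\cT_h^\vee$ by a lisse sheaf. The former has no sections,
and the latter has the same sections over $k[\epsilon]$ as over $k$.

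(c) By (b), the connected part of $G_b$ has constant height $a$ over
$R_{\{a,b\}}/\fa_a$. Thus $G_b$ has a connected-\'etale sequence over
$R_{\{a,b\}}$. The F-gauge of the connected part is a subbundle of
$\cT_b$ with the properties that characterize $\cT_a$.
\end{proof}

\section{Quadratic extension data}\label{sec:data}

In this section we encode the slope filtration in terms of $p$-divisible
groups, in a form that also makes sense over $\Eoo$ rings.

\subsection{Tate modules}

Let $A$ be a $p$-complete connective $\Eoo$ ring. Consider the connective
$A$-algebras in which $p$ is nilpotent, with the fppf topology. Here and
below, sites are made small by a cardinality bound. Finite flat schemes
over this site are the same as finite flat $A$-schemes.

Let $\cD(A)$ be the $\infty$-category of $p$-complete sheaves of
$\ZZ$-module spectra on this site, with the completed tensor product. It
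is the limit of its $\ZZ/p^n$-linear versions. For a non-connective ring
we use the connective cover. As $p$ is odd, $\Sym^2$ and $\wedge^2$ are
summands of the tensor square, and $\Sym^2(T[1])=(\wedge^2T)[2]$.

For an ordinary ring $S$, define $\cD^\cl(S)$ in the same way with
ordinary algebras only. Restriction to these is the \emph{truncation}
$\cD(A)\to\cD^\cl(\pi_0A)$. It is symmetric monoidal, preserves limits and
colimits, and sends a flat affine scheme to the spectrum of its $\pi_0$.
We will use two facts.
\begin{itemize}
\item[(T1)] The Tate module embeds $p$-divisible groups fully faithfully
into $\cD(A)$. The image consists of the $T$ for which $T/p$ is a finite
flat group scheme, and it is closed under extensions. By flatness, a map
between such objects is an equivalence if its truncation is.
\item[(T2)] Lisse sheaves $Q$ over $A$ and over $\pi_0A$ are the same, and
truncation induces an equivalence on $\Map(Y,Q[k])$ for all $Y$ and $k$.
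Indeed, $Q/p^n$ is the sheaf
$A'\mapsto\RG_{\mathrm{et}}(\pi_0A',Q/p^n)$, which is right Kan extended
from ordinary rings.
\end{itemize}
Sheafified syntomic cohomology is an exact lax symmetric monoidal functor
$\uG$ from F-gauges over $S$ to $\cD^\cl(S)$. By
Theorem~\ref{thm:dieudonne}, it sends a bundle with weights in $\{0,1\}$
to the Tate module of its $p$-divisible group.

\subsection{Exterior squares}

Let $G$ be a $p$-divisible group of dimension $1$ and height $h$ over an
ordinary $p$-complete ring. It has an exterior square $\wedge^2G$, a
$p$-divisible group of height $\binom h2$ whose formation commutes with
base change. The group $(\wedge^2G)[p^n]$ receives the universal
alternating pairing from $G[p^n]$ to a finite flat group scheme. See
\cite[Section 3.5]{HL13} and \cite{Hed10}. We write $\Lambda(G)$ for its
Tate module.

\begin{lemma}\label{lem:wedge}
If $\cT$ is the F-gauge of $G$, the map $\Lambda(G)\to\uG(\wedge^2\cT)$
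given by the universal property is an isomorphism.
\end{lemma}

\begin{proof}
The bundle $\wedge^2\cT$ has weights in $\{0,1\}$, so this is a map of
$p$-divisible groups of the same height. It can be tested on geometric
fibers in characteristic $p$, hence on their universal deformations. The
base of such a deformation is a normal domain with an ordinary point. At
that point $\cT=\OO\{1\}\oplus\OO^{h-1}$, and the pairing generates the
target, so the map is an isomorphism. It is then an isomorphism at the
generic point, and everywhere by \cite[Theorem 4]{Tat67}.
\end{proof}

Now let $B$ be a $p$-complete even periodic $\Eoo$ ring. A
\emph{preorientation} of a $p$-divisible group $\GG$ over $B$ is a
$\ZZ$-linear map $\Sigma\,\QQ_p/\ZZ_p\to\GG(B)$. It is an
\emph{orientation} if it identifies $\GG^\circ$ with the Quillen formal
group of $B$. Orientations are preserved by base change. If $B$ is
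$K(m)$-local, the space of oriented groups of height $m$ is contractible,
with the Quillen $p$-divisible group as a point. See
\cite[Sections 2.1--2.5]{Lur19}.

\begin{theorem}\label{thm:tempered}
{\upshape(\cite[3.5.5, 4.4.16 and Section 4.7]{Lur19})}
For an oriented group $\GG$ over $B$, tempered cohomology gives a functor
$Z\mapsto\GG\{Z\}=\Spec B_\GG^Z$ on $\pi$-finite spaces. It is natural in
$\GG$, commutes with base change, and preserves finite products. Naturally
in the finite abelian $p$-group $H$, the scheme $\GG\{K(H,1)\}$ is
$\Hom(\hat H,\GG)$. The scheme $\GG\{K(\ZZ/p^n,2)\}$ is finite flat, and
the cup product identifies its truncation with
$(\wedge^2\GG^\cl)[p^n]$.
\end{theorem}

\begin{proposition}\label{prop:wedge}
For an oriented group $\GG$ with Tate module $T$, there are a Tate module
$\Lambda(\GG)$ and a map $\wedge^2T\to\Lambda(\GG)$, natural in $B$ and
$\GG$, which truncate to the classical ones. If $\GG'\to\GG$ is a
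monomorphism of oriented groups with \'etale quotient, then
\[
\xymatrix{
  \wedge^2T'\ar[r]\ar[d]&\wedge^2T\ar[d]\\
  \Lambda(\GG')\ar[r]&\Lambda(\GG)}
\]
is a pushout.
\end{proposition}

\begin{proof}
A functor that preserves finite products preserves connective
$\ZZ$-module objects and bilinear maps between them. Apply this to the
cup products $K(\ZZ/p^n,1)^2\to K(\ZZ/p^n,2)$, which are compatible as $n$
varies. In the limit we get a map
\[
  T\otimes T\longrightarrow
  \Lambda(\GG):=\lim_n\GG\{K(\ZZ/p^n,2)\},
\]
and we restrict it to $\wedge^2T$. The exact sequences
$\ZZ/p^r\to\ZZ/p^{r+n}\to\ZZ/p^n$ give sequences of finite flat group
schemes. These are exact after truncation, hence exact. Thus
$\Lambda(\GG)$ is a Tate module with the required truncation.

Let $Q=T/T'$. The pushout in question is filtered with graded pieces
$\Lambda(\GG')$, $T'\otimes Q$ and $\wedge^2Q$, so it is a Tate module. By
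(T1), its map to $\Lambda(\GG)$ can be tested after truncation. There,
Lemma~\ref{lem:wedge} identifies the filtration with the standard one on
$\wedge^2\cT$.
\end{proof}

\subsection{The data associated with K3 surfaces}

Fix a chart and a set $I$ of heights. Let $P_I$ be the poset of pairs
$i\leqslant j$ in $I$, where $(i,j)\leqslant(i',j')$ means
$i'\leqslant i$ and $j\leqslant j'$. Over $R_I$ put $\bar\cH=\cH/\OO\ell$
and
\[
  C_{ij}=\cT_i^\perp/(\cT_j+\OO\ell)\ \subset\ \bar\cH/\cT_j .
\]
By Proposition~\ref{prop:slope}, this is a diagram of lisse sheaves on
$P_I$. Let $c$ be the section of $\Sym^2\cH$ that is inverse to the cup
pairing. Its image in $\Sym^2(\bar\cH/\cT_j)$ lies in $\Sym^2C_{jj}$. This
defines compatible sections $q$ of the sheaves $\Sym^2C_{ij}$.

\begin{definition}\label{def:datum}
A \emph{classical $I$-datum} over a $p$-complete $R_I$-algebra consists of
\begin{itemize}
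\item[(i)] a diagram $(G_j)$ of one-dimensional $p$-divisible groups on
the ordered set $I$, with Tate modules $T_j$ and exterior squares
$\Lambda_j$;
\item[(ii)] a natural transformation $e\colon C_{ij}\to T_j[1]$ on $P_I$;
\item[(iii)] a null-homotopy $\eta$ of the natural transformation
\[
  \kappa(e)\colon\ZZ_p\xrightarrow{\ q\ }\Sym^2C_{ij}
  \xrightarrow{\ \Sym^2e\ }(\wedge^2T_j)[2]\longrightarrow\Lambda_j[2].
\]
\end{itemize}
\end{definition}

The universal surface has such a datum $\xi_I$ over $R_I$. The groups are
those of Proposition~\ref{prop:slope}. On the level of F-gauges, $e$ is
the restriction of the boundary map $\bar\cH/\cT_j\to\cT_j[1]$. The
section $q$ lifts to $\Sym^2\bar\cH$, and the composite
$\bar\cH\to\cT_j[1]$ is canonically null. This gives $\eta$. Now apply
$\uG$ and Lemma~\ref{lem:wedge}. The construction is natural in the chart
and compatible with restriction to subsets of $I$.

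\subsection{Trivialized K3 surfaces}\label{sec:triv}

Let $I=\{h\}$ and $N=C_{hh}$, which has rank $21-2h$. For a fixed group
$G$, the pairs $(e,\eta)$ are the sections of the fiber $\cQ$ of $\kappa$.
This sheaf is pointed by the zero pair. It is the limit of the sheaves
\[
  \cQ_n=\fib\bigl(\kappa\colon\mathrm{B}(N^\vee\otimes G[p^n])
  \longrightarrow\mathrm{B}^2(\wedge^2G)[p^n]\bigr).
\]
Each $\cQ_n$ is connected, so it classifies torsors under its loop group
$V_n$. The map $\kappa$ factors through the diagonal into the smash
square, and the diagonal of $S^1$ is null. Hence $\Omega\kappa$ is null,
and
\begin{equation}\label{eq:V}
  V_n\cong(N^\vee\otimes G[p^n])\times(\wedge^2G)[p^n]
\end{equation}
as pointed schemes, compatibly in $n$. In particular, $V_n$ is finite
flat, and $V_{n+1}\to V_n$ is faithfully flat. The same discussion applies
to oriented groups, by Proposition~\ref{prop:wedge}.

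The trivializations of $\xi_{\{h\}}$ are thus represented by a faithfully
flat $R_h$-algebra $R_h^\triv$, the colimit of the rings of a tower of
$V_n$-torsors.

\begin{proposition}\label{prop:perfect}
The sequence $p,v_1,\dots,v_{h-1}$ is regular in $R_h$, and the ring
$R_h^\triv/\fa_h$ is perfect.
\end{proposition}

The first statement also follows from the known geometry of the height
strata, see \cite{Szy10} for $p\nmid d$.

\begin{proof}
Let $Y_0=\Spec(R_h/\fa_h)$, and let $Y_n\to Y_0$ be the $V_n$-torsor. We
work over $k=\overline{\FF}_p$. The groups $G_h$ and $\wedge^2G_h$ are
connected on $Y_0$, of dimensions $1$ and $h-1$. By \eqref{eq:V}, the
fibers of $Y_n\to Y_0$ and of $Y_n\to Y_{n-1}$, for $n\geqslant1$, are
infinitesimal, with tangent spaces of dimension
\[
  (21-2h)+(h-1)=20-h.
\]
On the other hand, $Y_0$ is cut out by $h$ equations in a regular scheme
of dimension $20$. So every $Y_n$ has dimension at least $20-h$ at each
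closed point.

We claim that a tangent vector $t$ of $Y_0$ which lifts compatibly to all
$Y_n$ is zero. For such a vector, $(e,\eta)$ is trivial over
$k[\epsilon]$. By Theorem~\ref{thm:dieudonne}, it is trivial already on
the level of F-gauges. The same then holds for the pair defined with
$\cH$ in place of $\bar\cH$. Write $\cT=\cT_h$ and
$\cN=\cT^\perp/\cT$. The null-homotopy of $e$ splits
$\cT^\perp\to\cN$. It gives an orthogonal decomposition
$\cH=\cN\oplus\cH_1$, where $\cH_1$ is an extension of $\cT^\vee$ by
$\cT$.

The homotopy $\eta$ now becomes a class in
$\HH^1(\wedge^2\cT)\subset\HH^1(\cT\otimes\cT)$, to which only the
$\cH_1$-component of $c$ contributes. The image of that component in
$\cH_1\otimes\cT^\vee$ is the coevaluation of $\cT\otimes\cT^\vee$. The
class is obtained from it by applying the boundary map
$\cT^\vee\to\cT[1]$. So it is the extension class of $\cH_1$, up to a
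unit. Since it vanishes, $\cH\cong\cT\oplus\cN\oplus\cT^\vee$.

The lisse sheaf $\cN$ is constant over $k[\epsilon]$. So is $\cT$, by
Lubin-Tate theory, because $v_1,\dots,v_{h-1}$ vanish. Therefore $\cH$ is
constant, and the Hodge filtration is constant for the crystalline
trivialization of de Rham cohomology. The Kodaira-Spencer map
\[
  \HH^1(X,T_X)\longrightarrow
  \Hom(\HH^0(X,\Omega^2_X),\HH^1(X,\Omega^1_X))
\]
is an isomorphism, so $t=0$. This proves the claim.

Fix a closed point. The tangent spaces of the $Y_n$ at its lifts are
finite-dimensional, so they form a Mittag-Leffler system. By the claim,
$Y_n\to Y_0$ is zero on tangent spaces for large $n$. For these $n$, the
tangent space of $Y_n$ has dimension $20-h$, so $Y_n$ is regular of that
dimension at the point. By flat descent this holds for all
$n\geqslant0$. The case $n=0$ gives the regular sequence.

All $Y_n$ are now smooth of dimension $20-h$. Comparison with the fibers
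shows that $Y_n\to Y_{n-1}$ is zero on all tangent spaces. Thus every
function on $Y_{n-1}$ has zero differential on $Y_n$ and is a $p$-th power
there. The colimit of the rings is reduced with surjective Frobenius.
\end{proof}

\section{Oriented lifts}\label{sec:lifts}

In this section we lift the data $\xi_I$ to $\Eoo$ rings. The space of
lifts turns out to be independent of $I$, and at each height there is a
universal lift.

\subsection{Spaces of lifts}

We say that an $\Eoo$ ring $B$ has \emph{height $m$} if it is even
periodic and $K(m)$-local, and $p,v_1,\dots,v_{m-1}$ is a regular sequence
in $\pi_0B$. Then $\pi_0B$ is $\fa_m$-adically complete, and $v_m$ is a
unit modulo $\fa_m$. Let $B$ be such a ring, for any $m\geqslant1$, and
let $x\colon R_I\to\pi_0B$ be a ring map.

\begin{definition}
An \emph{oriented $I$-datum} over $(B,x)$ is a triple as in
Definition~\ref{def:datum}, formed in $\cD(B)$ with a diagram $(\GG_j)$ of
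oriented $p$-divisible groups. The space $\cF_I(B,x)$ of \emph{lifts}
consists of the oriented $I$-data together with an isomorphism of their
truncation with $x^*\xi_I$.
\end{definition}

By Proposition~\ref{prop:slope}, a lift determines an isomorphism $\alpha$
of $x^*\Brhat$ with the formal group of $B$. It is compatible with base
change and with restriction to subsets of $I$.

\subsection{Change of height}

The next result is the form of T-duality that we need.

\begin{proposition}\label{prop:duality}
For non-empty $J\subset I$, the restriction $\cF_I(B,x)\to\cF_J(B,x)$ is
an equivalence.
\end{proposition}

\begin{proof}
First, let $J=\{a\}$ with $a=\min I$. The pair $(a,j)$ is terminal among
the pairs with second entry at most $j$. Hence $e$ amounts to a natural
transformation $C_{aj}\to T_j[1]$ on $I$, and $\eta$ to a null-homotopy at
$(a,a)$. In $\xi_I$ the squares
\begin{equation}\label{eq:square}
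\vcenter{\xymatrix{
  C_{aa}\ar[r]\ar[d]&C_{aj}\ar[d]\\
  T_a[1]\ar[r]&T_j[1]}}
\end{equation}
are pushouts. By (T1), they are pushouts in every lift. Conversely, given
an $\{a\}$-datum, these pushouts define extensions of \'etale groups by
$\GG_a$, which inherit its orientation. So the $I$-data with this pushout
property are equivalent to the $\{a\}$-data, in both the oriented and the
classical case. This settles $J=\{a\}$.

By the two-out-of-three property, it remains to treat $I=\{a<b\}$ and
$J=\{b\}$. Put
\[
  N'=C_{aa},\quad N=C_{bb},\quad Q=\cT_b/\cT_a,\quad
  M=\cT_b^\perp/(\cT_a+\OO\ell).
\]
Then $Q\subset M\subset N'$, with $M/Q=N$ and $N'/M=Q^\vee$. By the first
step, we have to study the map $\cF_{\{a\}}\to\cF_{\{b\}}$ that sends
$(\GG_a,e',\eta')$ to the following datum $(\GG_b,e,\eta)$. The object
$T_b[1]$ is the cofiber of $e'\colon Q\to T_a[1]$. The map $e$ is induced
by $e'|M$ on the cofibers by $Q$. The homotopy $\eta$ is the image of
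$\eta'$, using that $q$ has the same image in $\Sym^2C_{ab}$ from $N'$ as
from $N$.

Second, the assignment $(\GG_a,e'|M)\mapsto(\GG_b,e)$ is an equivalence
between the spaces of lifts of these pairs. Indeed, by (T2) the classical
quotient $T_b\to Q$ lifts uniquely. So does the identification of
$N\to T_b[1]\to Q[1]$ with the extension class of $M$. Passing to fibers
recovers $(\GG_a,e'|M)$. The orientation factors uniquely through
$\GG_a$, because the points of an \'etale group are discrete.

Third, fix such a pair. Let $\cZ_a$ be the sheaf of extensions $e'$ from
$M$ to $N'$ together with a null-homotopy $\eta'$ of $\kappa(e')$. Let
$\cZ_b$ be the sheaf of null-homotopies $\eta$ of $\kappa(e)$. We will
show that the fiber of $\cZ_a\to\cZ_b$ over any section $\eta$ is a limit
of finite \'etale schemes. Such a fiber has the same sections over $B$
and over $\pi_0B$. The spaces of lifts of the classical sections to
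$\cZ_a$ and to $\cZ_b$ then agree, which completes the proof.

The fiber consists of the $e'$ together with a null-homotopy of
\[
  o(e')=(\kappa(e'),\eta)\in
  \Omega^\infty\fib(\Lambda_a[2]\to\Lambda_b[2]).
\]
It is the limit of its analogues modulo $p^n$, and these can be examined
locally in the flat topology. So we may assume that $e'|M$ is null and
that $N'=Q\oplus N\oplus Q^\vee$.

The section $q$ on $N'$ is the sum of the section $q$ on $N$, the
coevaluation $u\in Q\otimes Q^\vee$, and terms in $Q\otimes N$ and
$\Sym^2Q$. Changing the lift of $Q^\vee$ to $N'$ removes these last terms.
Now $T_b=T_a\oplus Q$, and Proposition~\ref{prop:wedge} gives
\[
  \fib(\Lambda_a[2]\to\Lambda_b[2])
  =(Q\otimes T_a[1])\oplus(\wedge^2Q)[1].
\]
An extension $e'$ is a map $\delta\colon Q^\vee\to T_a[1]$. The square
\eqref{eq:square} for $j=b$ is the direct sum of the three squares
\[
\xymatrix@=20pt{Q\ar[r]\ar[d]&0\ar[d]\\0\ar[r]&Q[1],}\qquad
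\xymatrix@=20pt{N\ar@{=}[r]\ar[d]&N\ar[d]\\0\ar@{=}[r]&0,}\qquad
\xymatrix@=20pt{Q^\vee\ar@{=}[r]\ar[d]_\delta&Q^\vee\ar[d]^\delta\\
T_a[1]\ar@{=}[r]&T_a[1],}
\]
of which the first is the suspension square. The summand of $q$ on $N$
contributes nothing to $o(\delta)$, and $\eta$ contributes a constant. The
summand $u$ lies in the tensor product of the first and third squares. It
contributes $(1\otimes\delta)(u)\in Q\otimes T_a[1]$.

Up to a translation, $o$ is therefore an equivalence onto the first factor
of its target. Its fiber is a torsor under $\wedge^2Q/p^n$. By flat
descent, the fiber modulo $p^n$ is a finite \'etale scheme.
\end{proof}

\subsection{Existence and uniqueness at one height}

Let $S$ be a flat noetherian $R$-algebra with $S=\LL_mS$, such that
$R/p\to S/p$ is relatively perfect. Then $S$ is an $R_m$-algebra. For a
ring $B$ of height $m$ put
\[
  \cX(B)=\coprod_{x\colon S\to\pi_0B}\cF_{\{m\}}(B,x).
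\]

\begin{proposition}\label{prop:universal}
The functor $\cX$ on rings of height $m$ is corepresentable. A point of
$\cX(E)$ is universal if and only if its map $x\colon S\to\pi_0E$ is an
isomorphism.
\end{proposition}

\begin{proof}
The group $\GG_m$ in a lift is the Quillen $p$-divisible group of $B$. By
Section~\ref{sec:triv}, a point of $\cX(B)$ thus consists of $x$, the
isomorphism $\alpha$ of formal groups, a compatible system of
$V_n$-torsors over $B$, and an isomorphism of its truncation with the
classical system.

Call a map of rings of height $m$ a \emph{cover} if it is faithfully flat
on $\pi_0/\fa_m$. Because the generators of $\fa_m$ form a regular
sequence, a cover is faithfully flat modulo every power of $\fa_m$. For
the same reason, its $K(m)$-local base changes are again covers, with
homotopy given by the completed tensor product. Flat descent modulo the
powers of $\fa_m$ shows that homotopy groups and finite projective modules
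satisfy descent for covers. Hence $\cX$ and all corepresentable functors
are sheaves.

Let $\cX'(B)$ be the space of points of $\cX(B)$ with a trivialization of
the system of torsors. Put $S'=S\otimes_{R_m}R_m^\triv$. Then $\cX'(B)$ is
the set of pairs of a ring map $S'\to\pi_0B$ and an isomorphism $\alpha$.
The ring $S'/\fa_m$ is relatively perfect over the perfect ring
$R_m^\triv/\fa_m$, so it is perfect. Here we have used
Proposition~\ref{prop:perfect}, which also shows that the generators of
$\fa_m$ form a regular sequence in $S'$.

Let $E^0$ be the Lubin-Tate spectrum of the formal group $\Brhat$ over
$S'/\fa_m$. By \cite[5.0.2, 5.1.5 and 5.4.1]{Lur18}, it has height $m$,
and $\pi_0E^0$ is the universal deformation ring. Moreover, $\Map(E^0,B)$
is the set of pairs of a ring map $S'/\fa_m\to\pi_0B/\fa_m$ and an
isomorphism of formal groups over it. The classifying map from $\pi_0E^0$
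to the $\fa_m$-adic completion of $S'$ is an isomorphism modulo a regular
sequence, so it is an isomorphism. The universal property of the
deformation ring now shows that $E^0$ corepresents $\cX'$.

The fiber of $\cX'\to\cX$ over a point of $\cX(B)$ is corepresented by the
$K(m)$-localized colimit of the rings of the $V_n$-torsors. This is a
cover of $B$, and its $\pi_0$ is the completion of $\pi_0B\otimes_SS'$. So
$\cX'\to\cX$ is an effective epimorphism of sheaves. Its \v{C}ech nerve is
corepresented by a cosimplicial ring $E^\bullet$ with
\[
  \pi_{2k}E^\bullet=\omega^{\otimes k}\otimes
  \bigl(S'^{\,\otimes_S(\bullet+1)}\bigr)^\wedge_{\fa_m}.
\]
By flat descent, the totalization $E$ has height $m$ and $\pi_0E=S$. The
map $E\to E^0$ is a cover with \v{C}ech nerve $E^\bullet$, as one sees on
homotopy groups. Thus $\cX$ and $\Map(E,-)$ are both the geometric
realization, in sheaves, of $\Map(E^\bullet,-)$.

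Finally, any point of $\cX(E')$ for which $x$ is an isomorphism is
classified by a map $E\to E'$ that is bijective on $\pi_0$. Both rings are
even periodic, so this map is an equivalence.
\end{proof}

\section{Applications to $\Eoo$ structures on K3 spectra}\label{sec:sheaf}

In this section we assemble the universal lifts into a sheaf.

\subsection{Gluing the heights}

Let $\cJ$ be the category of pairs $(U,I)$ of a chart and a non-empty set
of heights. A morphism $(U,I)\to(U',I')$ is a map $U'\to U$ over $\M$
together with an inclusion $I\subset I'$. It induces a ring map
$R_I\to R'_{I'}$. For $x\colon R_I\to\pi_0B$ put
\[
  \cF(U,I,B,x)=\colim_{\emptyset\neq J\subset I}\cF_J(B,x),
\]
where the colimit is taken along the restriction maps. This space is
covariant in all its variables, since enlarging $I$ enlarges the indexing
poset. That poset is contractible. By Proposition~\ref{prop:duality}, the
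colimit is therefore equivalent to each of its terms.

Let $\widetilde\cJ$ be the full subcategory of the $\infty$-category of
elements of $\cF$ on the objects for which $B$ has height $\min I$ and $x$
is an isomorphism.

\begin{proposition}\label{prop:glue}
The projection $\widetilde\cJ\to\cJ$ is an equivalence.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fracture}, Proposition~\ref{prop:universal} applies to
$S=R_I$ and $m=\min I$. It shows that the projection is essentially
surjective.

Take objects with rings $B$ and $B'$, and a morphism $(U,I)\to(U',I')$
between their images. We must show that the space of morphisms above it is
contractible. If $\min I'=\min I$, this space is a fiber of the
equivalence $\Map(B,B')\to\cX(B')$.

Otherwise $m=\min I'$ is smaller than $\min I$. The generators of $\fa_m$
form a regular sequence in $R_I$. Hence $L_{K(m)}B$ is even, with
$\pi_0=\LL_mR_I=R_{I\cup\{m\}}$. With the induced lift, it is an object of
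$\widetilde\cJ$ over $(U,I\cup\{m\})$. Maps $B\to B'$ factor uniquely
through it, and the ring map $R_I\to R'_{I'}$ extends uniquely to
$\LL_mR_I$. This reduces us to the first case.
\end{proof}

We obtain a functor $(U,I)\mapsto E_I(U)$ from $\cJ$ to $\Eoo$ rings, with
natural identifications $\pi_0E_I(U)=R_I$ and natural isomorphisms
$\alpha$. Together with its lifts, this functor is unique up to a
contractible choice.

\begin{lemma}\label{lem:adams}
This functor has an automorphism $\psi$ which acts on $\pi_{2k}$ as
multiplication by $2^k$.
\end{lemma}

\begin{proof}
The rule $(\GG_j,e,\eta)\mapsto(\GG_j,2e,4\eta)$ is a natural
self-equivalence of oriented data and of classical data. On the ordinary
groupoid of classical data, multiplication by $2$ on the groups $G_j$ is a
natural isomorphism from the identity to this rule. We get an automorphism
of the functor $\cF$ that changes $\alpha$ by a factor $2^{\pm1}$. By
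Proposition~\ref{prop:glue}, it is realized by a natural automorphism of
the rings $E_I(U)$. This is the identity on $\pi_0$ and multiplication by
$2^{\pm1}$ on the formal group. Take it or its inverse.
\end{proof}

\subsection{The sheaf}

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime and $d\geqslant1$. There is a sheaf $\Otop$ of
$\Eoo$ ring spectra on the \'etale site of $\Mfin$ over $\ZZ_{(p)}$ with
the following properties. For each chart $U$, the ring spectrum $\Otop(U)$
is even periodic and Landweber exact, with
\[
  \pi_{2k}\Otop(U)\cong\HH^0(U,\omega^{\otimes k}),
\]
and its formal group is isomorphic to the formal Brauer group of the
universal K3 surface over $U$. These isomorphisms are natural in $U$.
\end{theorem}

\begin{proof}
Put $E(U)=\lim_IE_I(U)$. The isomorphisms $\alpha$ give natural
identifications $\pi_{2k}E_I(U)=\omega^{\otimes k}\otimes R_I$. By
Lemma~\ref{lem:fracture}, the spectral sequence of this finite limit
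collapses. So $E(U)$ is even periodic, with
$\pi_{2k}=\omega^{\otimes k}\otimes\hat R$. The isomorphisms $\alpha$ over
the rings $R_I$ are compatible, so they define one over their limit
$\hat R$.

It remains to add the generic fiber. Let $A=E(U)[1/p]$. By
Lemma~\ref{lem:adams}, the connective cover of the homotopy fixed points
of $\psi$ on $A$ is the ordinary ring $\hat R[1/p]$. Thus $A$ is naturally
an $R[1/p]$-algebra, and $\psi$ is linear. Likewise,
$\tau_{\geqslant2}\fib(\psi-2)$ has the single homotopy group $\pi_2A$.
This gives a natural linear map $\omega[1/p][2]\to A$, and hence an
$\Eoo$ map
\[
  \Sym_{R[1/p]}\bigl(\omega[1/p][2]\bigr)\longrightarrow A.
\]
It factors uniquely through the localization $E_\QQ(U)$ of the source at a
generator of $\pi_2$. We have $\pi_{2k}E_\QQ(U)=\omega^{\otimes k}[1/p]$.
Define
\[
  \Otop(U)=E(U)\times_AE_\QQ(U).
\]
The exact sequence $0\to R\to\hat R\oplus R[1/p]\to\hat R[1/p]\to0$ gives
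the stated homotopy groups.

Over a $\QQ$-algebra, there is a unique isomorphism of formal groups with
a given effect on $\omega$. So $\alpha$ extends naturally from $\hat R$ to
$R$. Landweber exactness follows from Proposition~\ref{prop:perfect}, as
$R_h$ is faithfully flat over the local rings of $R$ at points of height
$h$. Finally, the homotopy presheaves are quasi-coherent and have no
higher cohomology on affine schemes. Hence $\Otop$ satisfies \'etale
descent.
\end{proof}

The global sections $\Otop(\Mfin)$ are a K3 analogue of the $p$-local
spectrum of topological modular forms. Their descent spectral sequence
starts from the groups $\HH^s(\Mfin,\omega^{\otimes k})$.

\subsection{The supersingular locus}

The theorem cannot be extended as it stands to a larger open substack of
$\M$. At a supersingular point, all of $p,v_1,v_2,\dots$ lie in the
maximal ideal of a noetherian local ring. They cannot form a regular
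sequence, so the formal Brauer group is not Landweber exact there. This
does not rule out $\Eoo$ K3 spectra that are not Landweber exact, and
that question remains open.

\section{Symmetries}\label{sec:symmetries}

In this section we return to the local situation of \cite{Szy09}, now at
an arbitrary finite height.

\subsection{Actions on the local K3 spectra}

Let $(X,L)$ be a $p$-primitively polarized K3 surface of finite height $h$
over an algebraically closed field $k$ of odd characteristic $p$. Let
$S_L$ be its formal deformation space over the Witt vectors $W(k)$.

\begin{theorem}\label{thm:local}
There is an even periodic $K(h)$-local $\Eoo$ ring spectrum $E(X,L)$ with
\[
  \pi_{2n}E(X,L)\cong\HH^0(S_L,\omega^{\otimes n})
\]
whose formal group is the formal Brauer group of the universal
deformation. Together with a lift of the datum $\xi_{\{h\}}$, it is unique
up to a contractible choice. The group $\Aut(X,L)$ acts on it coherently
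by $\Eoo$ maps, inducing the geometric action on homotopy groups. The
order of this group may be divisible by $p$.
\end{theorem}

\begin{proof}
The ring $S=\OO(S_L)$ is a completion of $R\otimes W(k)$ at a $k$-point,
for some chart. It is flat over $R$, relatively perfect modulo $p$, and
equal to $\LL_hS$. Proposition~\ref{prop:universal} gives existence and
uniqueness.

By the uniqueness in Proposition~\ref{prop:slope}, the datum over $S$
depends only on the universal deformation. So $\Aut(X,L)$ acts on $S$ and
on this datum, and hence on the functor $\cX$. By the Yoneda lemma it acts
on the corepresenting object.
\end{proof}

For $h=1$ the exterior square vanishes, and a datum is just an extension
of an \'etale $p$-divisible group by the formal Brauer group. In that case
the construction is an instance of Lurie's. The uniqueness statement here
is relative to the lift, whereas the one in \cite{Szy09} is relative to a
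$\theta$-algebra; neither statement is used to prove the other.

\subsection{Examples: wild automorphisms}

In characteristic $11$, consider the elliptic K3 surfaces
\[
  y^2=x^3+\varepsilon x^2+t^{11}-t
\]
studied in \cite{DK09}. They have the automorphism $t\mapsto t+1$ of order
$11$. The general one has Picard number $2$ by \cite{Sch13}, so it has
finite height by the Tate conjecture \cite{Mad15}. Summing an ample class
over its orbit and passing to the primitive class gives an invariant
polarization $L$. By Theorem~\ref{thm:local}, the wild group $\ZZ/11$ acts
on $E(X,L)$ by $\Eoo$ maps, and the homotopy fixed points are an $\Eoo$
ring spectrum.

\end{document}
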